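\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\bA{{\mathbb A}}
\def\g{\mathfrak{g}}
\def\s{\mathfrak{s}}
\def\cO{{\mathcal O}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Transparent pairs on Anosov surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented surface with Anosov geodesic flow and let $G$ be any compact connected Lie group. We prove that every transparent pair, formed by a $G$-connection and a Higgs field, arises from the trivial pair through finitely many B\"acklund transformations. More generally, two pairs with cohomologous cocycles are related by such transformations. For $G=U(n)$ this describes all pairs with given Wilson loops along closed geodesics. The main analytic step is that, for an arbitrary complex pair, smooth solutions of the transport equation have finite Fourier series.
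\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected oriented Riemannian surface, with unit circle bundle $\pi:SM\to M$, geodesic flow $\phi_t$ and geodesic vector field $X$. We call $M$ {\it Anosov} if $\phi_t$ is Anosov. Fix a compact connected Lie group $G\subset U(n)$ with Lie algebra $\g$. A {\it $G$-pair} $(A,\Phi)$ consists of a connection $A$ on a principal $G$-bundle $P\to M$ and a section $\Phi$ of $\ad P$, the Higgs field. In a local trivialization $A+\Phi$ is a $\g$-valued function on $SM$, and solving
\[\dot C+(A+\Phi)C=0\]
along geodesics gives a cocycle over $\phi_t$. The pair is {\it transparent} if this cocycle is the identity around every closed geodesic.

\begin{Definition}{\rm A {\it conjugacy} from a pair $(A_0,\Phi_0)$ on $P_0$ to a pair $(A,\Phi)$ on $P$ is a smooth isomorphism $u:\pi^*P_0\to\pi^*P$ which intertwines the cocycles. In local trivializations this means
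\[X(u)+(A+\Phi)u-u(A_0+\Phi_0)=0.\]
A conjugacy that does not depend on the velocity is a {\it gauge equivalence}.}
\end{Definition}

On an Anosov surface the transparent pairs are those conjugate to the trivial pair. Paternain \cite{P} proved that if $M$ has negative curvature, then all transparent $SO(3)$-pairs on the trivial bundle are produced by iterating a B\"acklund transformation. This extended his earlier work on connections \cite{P09,P11}. The proof has two parts. First, the conjugacy is shown to have finite Fourier series in the velocity; this uses the sign of the curvature, and the Anosov case is left open in \cite{P}. Second, its degree is lowered step by step, using linear algebra special to $SO(3)$.

The first part has since been extended to skew-Hermitian pairs in all dimensions \cite{GPSU} and to arbitrary complex pairs \cite{PS1}, both times in negative curvature. On Anosov surfaces it is known for $A=\Phi=0$, where it amounts to tensor tomography \cite{PSU,Gu}. We are not aware of an extension of the second part to groups of higher rank. In the present paper we remove the restrictions on both the curvature and the group. We begin with the following result (Theorem \ref{thm:finite}).

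\medskip

\noindent{\bf Theorem A.} {\it Let $E$ be a complex vector bundle over an Anosov surface, with an arbitrary connection $A$ and an arbitrary endomorphism $\Phi$. If $u$ is a smooth section of $\pi^*E$ and $X(u)+(A+\Phi)u$ has finite Fourier series, then so does $u$.}

\medskip

The proof takes place on the transport twistor space of Bohr and Paternain \cite{BP}. We show that the Anosov property makes this complex surface strongly pseudoconvex. We then combine the invariant distributions of \cite{PSU} with weighted $L^2$ estimates for $\bar\partial$ to extend $u$ meromorphically, with a pole only along the zero section. As a by-product the twistor space has holomorphically convex interior, which answers a question of Bohr, Lefeuvre and Paternain \cite[Section 1.1]{BLP}.

For the classification we use B\"acklund transformations of two kinds. The first is governed by the equation $-\star d_A\xi=[d_A\xi,\xi]$ from \cite{P}. Here $\xi$ is a section of $\ad P$ whose values are {\it minuscule}, by which we mean
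\[\exp(2\pi\xi)=\Id,\qquad (\ad\xi)^3+\ad\xi=0.\]
The second takes values in the $SU(2)$ of a long root, and is determined by a holomorphic line subbundle of a rank two bundle built from $\Phi$. Our main result is the following (Theorem \ref{thm:main}).

\medskip

\noindent{\bf Theorem B.} {\it Let $M$ be an Anosov surface and $G$ a compact connected Lie group. Two $G$-pairs are conjugate if and only if, up to gauge, one is obtained from the other by finitely many B\"acklund transformations. In particular, the transparent $G$-pairs are exactly those obtained in this way from the trivial pair.

Transformations of the first kind suffice if and only if, for each simple ideal of $\g$, some minuscule element has a non-zero component in that ideal.}

\medskip

The last condition holds for $U(n)$ and $SO(n)$. For $SO(3)$ the first kind is precisely the transformation of \cite{P}, so the main theorem of that paper holds on every Anosov surface. The condition fails for $G_2$, $F_4$ and $E_8$, so a second kind cannot be avoided. For $U(n)$ we also obtain a unique factorization, and hence a list of the transparent pairs without repetitions (Theorem \ref{thm:unitary}).

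The {\it Wilson loops} of a $U(n)$-pair are the traces of its cocycle around the primitive closed geodesics. Ceki\'c and Lefeuvre \cite{CL} showed that they determine a connection locally near generic points in dimension at least three. They also proved global uniqueness in special cases, such as flat connections, or small curvature over a negatively curved base. Their Livsic theorem and the results above give a complete answer on Anosov surfaces (Corollary \ref{cor:semistable} and Theorem \ref{thm:unitary}).

\medskip

\noindent{\bf Theorem C.} {\it Two $U(n)$-pairs on an Anosov surface have the same Wilson loops if and only if they are related by finitely many B\"acklund transformations of the first kind. If in addition the two connections define semistable holomorphic bundles of the same degree, then the pairs are gauge equivalent.}

\medskip

As in \cite{P11,P}, the algebraic part is modelled on the theory of harmonic maps. The factorization for $U(n)$ adapts that of Uhlenbeck \cite{U} and Segal \cite{Seg}. The special role of $G_2$, $F_4$ and $E_8$ appears in Burstall and Rawnsley \cite{BR}, and the Bruhat decomposition was used to treat all compact groups by Burstall and Guest \cite{BG}. Building loops out of minuscule and quasi-minuscule ones is also a familiar device, see \cite{NP}. For non-compact groups we do not obtain a B\"acklund factorization, but Remark \ref{rem:complex} reduces the case of $GL(n,\C)$ to that of $U(n)$.

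\section{Cocycles and auxiliary results}\label{sec:aux}

We use the Livsic theorem in the following form.

\begin{Theorem}[{\cite[Theorem 1.3]{CL}}] Consider a smooth transitive Anosov flow on a closed manifold and two Hermitian vector bundles with unitary connections. Suppose that their holonomies around each primitive closed orbit have the same trace. Then there is a smooth unitary isomorphism between the bundles which intertwines parallel transport along the flow.
\end{Theorem}

\begin{Corollary}\label{cor:livsic} Let $M$ be Anosov. Two $U(n)$-pairs have the same Wilson loops if and only if they are conjugate. A $G$-pair is transparent if and only if there is a conjugacy to it from the trivial pair, and this conjugacy is unique up to a constant in $G$ acting on the right.
\end{Corollary}

\begin{proof} The cocycle of a pair is parallel transport for the unitary connection $\pi^*A+\Phi\,\alpha$, where $\alpha$ is the contact form of $SM$. Since $\phi_t$ is transitive, the first claim follows. For a transparent $G$-pair we obtain a smooth unitary frame of $\pi^*(P\times_G\C^n)$ that is invariant under the cocycle. After multiplication by a constant it lies in $\pi^*P$ at a point with dense orbit, and hence everywhere. Uniqueness follows from transitivity, and the converse implications are clear.
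\end{proof}

The rest of this section recalls standard facts about the complexification $G^c\subset GL(n,\C)$ and its Lie algebra $\g^c$.

\subsection{Polynomial loops} Fix a maximal torus of $G$, with Lie algebra $\mathfrak t$, and an invariant norm on $i\g$. A {\it cocharacter} is an element $\gamma\in i\mathfrak t$ with $\exp(2\pi i\gamma)=\Id$. It defines a homomorphism $\lambda\mapsto\lambda^\gamma$ from $\C^*$ to $G^c$. Let $\g_j(\gamma)$ be the $j$-eigenspace of $\ad\gamma$, and let $Q(\gamma)$ be the parabolic subgroup with Lie algebra $\bigoplus_{j\geq0}\g_j(\gamma)$. We have $G^c=G\,Q(\gamma)$.

Let $\cG$ be the group of germs at $\lambda=0$ of holomorphic maps into $G^c$. Then
\begin{equation}\label{eq:parabolic}
\lambda^\gamma q\lambda^{-\gamma}\in\cG\quad\text{whenever $q\in\cG$ takes values in $Q(\gamma)$.}
\end{equation}
A loop $u:S^1\to G$ with finite Fourier series is a Laurent polynomial in $\lambda=e^{i\theta}$ which maps $\C^*$ into $G^c$. By the Cartan (or Bruhat) decomposition \cite[Chapter 8]{PrS} it can be written as
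\begin{equation}\label{eq:cartan}
u=b\,\lambda^{-\gamma}c,\qquad b,c\in\cG,
\end{equation}
with a cocharacter $\gamma$ that is unique up to the Weyl group. We call $\gamma$ the {\it type} of $u$.

\begin{Lemma}\label{lem:minuscule} If $\Ad u$ has a pole of order at most one at $\lambda=0$, then $u^{-1}\partial_\theta u$ is a constant minuscule element of $\g$.
\end{Lemma}

\begin{proof} By (\ref{eq:cartan}) the eigenvalues of $\ad\gamma$ lie in $\{-1,0,1\}$. Write $b=k\exp(\lambda y(\lambda))\,q$ with $k\in G$, $q\in Q(\gamma)$ and $y$ holomorphic. Then $\lambda^\gamma k^{-1}b\lambda^{-\gamma}\in\cG$, so $c':=\lambda^\gamma k^{-1}u\in\cG$. Thus $c'$ and its inverse are polynomials in $\lambda$. Since $c'$ is unitary on $S^1$, it is constant. Hence $u=k\lambda^{-\gamma}c'$ with $k,c'\in G$.
\end{proof}

\subsection{Long roots} Let $\s$ be a simple ideal of $\g^c$ and let $\cO\subset\s$ be the adjoint orbit of a long root vector. It spans $\s$, the set $\cO\cup\{0\}$ is a closed cone, and the lines in this cone form a flag manifold on which $G$ acts transitively. Let $\beta$ be a long root of $\s$, with coroot $\beta^\vee$. The eigenvalues of $\ad\beta^\vee$ lie in $\{0,\pm1,\pm2\}$, the spaces $\g_{\pm2}(\beta^\vee)$ are the root lines of $\pm\beta$, and $Q(\beta^\vee)$ is the stabilizer of the root line of $\beta$. Consequently, for a suitably normalized invariant bilinear form $\langle\cdot,\cdot\rangle$ on $\s$, extended by zero to the other ideals,
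\begin{equation}\label{eq:extremal}
[e,[e,y]]=-2\langle e,y\rangle e\qquad(e\in\cO,\ y\in\g^c).
\end{equation}
Call $e\in\cO$ a {\it unit} vector if $\langle e,e^*\rangle=1$. It then determines a homomorphism $\iota_e:SL(2,\C)\to G^c$ which maps $SU(2)$ into $G$, and whose derivative takes the standard upper and lower nilpotent matrices to $e$ and $e^*$. For $\nu=ye$ with $y\in\C$, and $\tau\in\C$ with $(y,\tau)\neq(0,0)$, set
\begin{equation}\label{eq:a}
a(\nu,\tau):=\iota_e\left(\frac{1}{\sqrt{|\tau|^2+|y|^2}}\begin{pmatrix}\tau&y\\-\bar y&\bar\tau\end{pmatrix}\right)\in G.
\end{equation}
This does not depend on the choice of unit vector in the line $\C e$.

\subsection{Meromorphic trivializations}\label{sub:mero} A holomorphic principal bundle over a compact Riemann surface with connected reductive structure group is algebraic \cite{Ser}, and therefore has a meromorphic section \cite[Theorem 1.9]{St}. In such a trivialization, a point of a flag manifold of the group gives a meromorphic section of the associated flag bundle. This section extends holomorphically over the whole surface, because the fibre is projective.

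\section{The set up}\label{sec:setup}

Let $V$ be the vertical vector field of $SM$ and $H=[V,X]$. Then $[H,V]=X$ and $[X,H]=KV$, where $K$ is the Gaussian curvature. In isothermal coordinates $V=\partial/\partial\theta$, with $\theta$ the angle coordinate, and $X(\theta)$ is a linear combination of $e^{\pm i\theta}$ with coefficients depending on the base point.

A smooth section of $\pi^*E$ has a Fourier expansion $u=\sum u_k$, where $u_k$ lies in the space $\Omega_k$ of sections with $Vu_k=iku_k$. Its {\it degree} is the supremum of the $|k|$ with $u_k\ne0$. Locally, pairs are the same thing as functions $A+\Phi=A_{-1}+\Phi+A_1$ of degree at most one. As in \cite{GK,P} we put
\[\eta_\pm=(X\mp iH)/2,\qquad \mu_\pm=\eta_\pm+A_{\pm1}.\]
These operators map $\Omega_k$ to $\Omega_{k\pm1}$, and the equation $X(u)+(A+\Phi)u=0$ becomes
\begin{equation}\label{eq:rec}
\mu_+u_{k-1}+\Phi u_k+\mu_-u_{k+1}=0,\qquad k\in\Z.
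\end{equation}
Let $\kappa$ be the canonical bundle of $M$. Then $\Omega_k$ is the space of sections of $E\otimes\kappa^k$, and $\mu_-$ is the $\bar\partial$-operator of the holomorphic structure induced by $A$ (see \cite[Section 3]{P}). In particular, the lowest Fourier mode of a solution of (\ref{eq:rec}) is holomorphic. We use the same notation on all associated bundles.

\subsection{Twistor space} On $Z:=SM\times(0,\infty)$, with last coordinate $t$, write $c=\cosh t$, $s=\sinh t$ and
\[L=\partial_t+iV,\qquad Y=e^t\eta_++e^{-t}\eta_-=cX-isH.\]
The structure equations give $[L,\bar L]=0$ and
\[[\bar L,\bar Y]=0,\qquad [L,\bar Y]=\frac{c^2+s^2}{cs}\,\bar Y-\frac1{cs}\,Y,\qquad [Y,\bar Y]=csK(L-\bar L).\]
Hence $Z$ is a complex surface with $T^{0,1}Z$ spanned by $\bar L$ and $\bar Y$. The map $(x,v,t)\mapsto(x,e^{-t}v)$ identifies it with the interior of the transport twistor space of \cite{BP}, with the zero section removed. Note that $\bar Y=X$ at $t=0$, and that $\bar L(e^{-kt}u_k)=0$ for $u_k\in\Omega_k$.

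For a function $\varphi$ on $Z$ and vector fields $W_1,W_2$ of type $(1,0)$, let
\[\varphi_{W_1\bar W_2}:=\partial\bar\partial\varphi(W_1,\bar W_2)=W_1\bar W_2\varphi-[W_1,\bar W_2]^{0,1}\varphi.\]
The brackets above give
\begin{equation}\label{eq:levi}
\begin{aligned}
\varphi_{L\bar L}&=L\bar L\varphi=\partial_t^2\varphi+V^2\varphi,\\
\varphi_{L\bar Y}&=L\bar Y\varphi-\frac{c^2+s^2}{cs}\,\bar Y\varphi=\bar YL\varphi-\frac1{cs}\,Y\varphi,\\
\varphi_{Y\bar Y}&=Y\bar Y\varphi+csK\bar L\varphi=c^2X^2\varphi+s^2H^2\varphi+csK\partial_t\varphi.
\end{aligned}
\end{equation}
We write $\cL(\varphi)$ for the matrix of this Levi form in the frame $\{tL,\,Y/c\}$. For instance,
\begin{equation}\label{eq:radial}
\cL(\varphi)=\diag(t^2\varphi'',\,K\varphi'\tanh t)\quad\text{if }\varphi=\varphi(t).
\end{equation}
Let $\omega_0$ be the Hermitian metric which makes this frame orthonormal. It is complete, since $\log t$ is proper and has bounded gradient. Its volume form is a constant multiple of $(t^2\tanh t)^{-1}dt\,d\mu$, where $\mu$ is the Liouville measure.

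\section{Finite Fourier series on Anosov surfaces}\label{sec:finite}

Throughout this section $M$ is Anosov. Our aim is the following result.

\begin{Theorem}\label{thm:finite} Let $A$ be any connection on a complex vector bundle $E\to M$ and let $\Phi$ be any endomorphism of $E$. Suppose that $X(u)+(A+\Phi)u=f$, where $u$ is smooth and $f$ has degree at most $m$. Then $u$ has finite degree, bounded in terms of $m$, the metric and the pair.
\end{Theorem}

We first construct a plurisubharmonic weight on $Z$. The next lemma provides it near $t=0$.

\begin{Lemma}\label{lem:boundary} There is a real $\psi\in C^\infty(SM)$ with $K+X^2\psi+(X\psi)^2<0$. For $\varphi_0:=-\log t-\psi$ there is $t_0>0$ such that $\cL(\varphi_0)$ is bounded and uniformly positive definite on $\{t\leq t_0\}$.
\end{Lemma}

\begin{proof} On an Anosov surface the Riccati equation $Xr+r^2+K=0$ has two continuous solutions $r^+>r^-$, smooth along the flow (see \cite{Eb} and \cite[Section 3]{PSU}). The function $y=(r^+-r^-)^{-1/2}$ satisfies $Xy=\frac12(r^++r^-)y$, and hence
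\[X^2y+Ky=-\tfrac14(r^+-r^-)^2y<0.\]
The strict inequalities $y>0$ and $X^2y+Ky<0$ persist if we replace $y$ by $\int\rho(\tau)\,y\circ\phi_\tau\,d\tau$, where $\rho$ is a smooth approximate identity of small enough support. They still persist if we then replace $y$ inside the integral by a smooth function that is uniformly close to it, because derivatives along $X$ fall on $\rho$. Let $\psi$ be the logarithm of the resulting smooth function. This proves the first claim.

By (\ref{eq:levi}), as $t\to0$ we have, uniformly on $SM$,
\[\cL(\varphi_0)\longrightarrow\begin{pmatrix}1&X\psi\\X\psi&-K-X^2\psi\end{pmatrix}.\]
This matrix is positive definite by the first claim.
\end{proof}

Integrating the inequality for $\psi$ shows that the mean value of $K$ is negative. We denote it by $-k_0$.

\begin{Lemma}\label{lem:interior} There is a smooth real function $p$ on $Z$, bounded on $\{t\geq1\}$, such that $\cL(p-t)=\diag(0,\,k_0\tanh t)$.
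\end{Lemma}

\begin{proof} Choose a real $q\in C^\infty(M)$ with $\Delta q=K+k_0$, where $\Delta q=(X^2+H^2)q=4\eta_\pm\eta_\mp q$. By \cite[Theorem 1.4]{PSU}, every smooth function on an Anosov surface is the zeroth Fourier mode of some $w\in H^{-1}(SM)$ with $Xw=0$. Take such a $w$ with $w_0=q$, and set
\[h:=\sum_{j\geq1}e^{-2jt}w_{2j}.\]
The series converges as a distribution on $Z$. Since $\eta_+w_{k-1}+\eta_-w_{k+1}=0$ for all $k$,
\[\bar Lh=0,\qquad \bar Yh=-e^{-t}\eta_+q.\]
Thus $\bar\partial h$ is smooth, and so is $h$. The maximum principle on the discs of $TM$ shows that $h$ is bounded on $\{t\geq1\}$.

Let $p:=q+h+\bar h$. Clearly $p_{L\bar L}=0$. Using the first expression for $\varphi_{L\bar Y}$ in (\ref{eq:levi}) for $h$, and the second for $\bar h$ and $q$, we find
\[h_{L\bar Y}=\frac{e^t\eta_+q}{cs},\qquad \bar h_{L\bar Y}=\frac{e^{-t}\eta_-q}{cs},\qquad q_{L\bar Y}=-\frac{e^t\eta_+q+e^{-t}\eta_-q}{cs}.\]
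Hence $p_{L\bar Y}=0$. Finally,
\[h_{Y\bar Y}=-\eta_+^2q-\tfrac14e^{-2t}\Delta q,\qquad q_{Y\bar Y}=\eta_+^2q+\eta_-^2q+\tfrac14(e^{2t}+e^{-2t})\Delta q,\]
and $\bar h_{Y\bar Y}$ is the conjugate of $h_{Y\bar Y}$. Therefore $p_{Y\bar Y}=cs\,\Delta q$, and (\ref{eq:radial}) completes the proof.
\end{proof}

\begin{Proposition}\label{prop:weight} There are a smooth real function $\varphi$ on $Z$ and constants $C_1,C_2>0$ such that $\omega:=i\partial\bar\partial\varphi$ is a K\"ahler metric uniformly equivalent to $\omega_0$, and
\[\varphi=-C_2\log t+O(1)\ \ (t\leq1),\qquad \varphi=-C_1t-\log t+O(1)\ \ (t\geq1).\]
\end{Proposition}

\begin{proof} Choose $b$ with $\{\varphi_0\geq b\}\subset\{t<t_0\}$, and then $t_1>0$ with $\{t\leq t_1\}\subset\{\varphi_0\geq b+1\}$. Let $\chi$ be a smooth convex function with $\chi=0$ on $(-\infty,b]$ and $\chi'=1$ on $[b+1,\infty)$. Then $\chi(\varphi_0)$ is plurisubharmonic on $Z$, vanishes for $t\geq t_0$, and differs from $\varphi_0$ by a constant for $t\leq t_1$.

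Let $\varphi_1:=C_1(p-t)-\log t$. By Lemma \ref{lem:interior} and (\ref{eq:radial}),
\[\cL(\varphi_1)=\diag\big(1,\,(C_1k_0-K/t)\tanh t\big).\]
For $C_1$ large this is bounded and uniformly positive definite on $\{t\geq t_1\}$. Take a smooth function $\zeta(t)$ equal to $0$ for $t\leq t_1/2$ and to $1$ for $t\geq t_1$, and put
\[\varphi:=C_2\,\chi(\varphi_0)+\zeta\varphi_1.\]
For $C_2$ large, the Levi form of the first term dominates that of the second on the compact set $\{t_1/2\leq t\leq t_1\}$. All the claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}] After adding a complementary bundle with any connection, we may assume that $E=M\times\C^n$. It is enough to bound the Fourier modes of $u$ from below, since $\bar u$ solves an equation of the same form. Set
\[\hat A:=e^tA_{-1}+\Phi+e^{-t}A_1,\qquad \hat f:=\sum_{|k|\le m}e^{-kt}f_k.\]
Both are annihilated by $\bar L$. Let $B$ be the matrix-valued $(0,1)$-form with $B(\bar L)=0$ and $B(\bar Y)=\hat A$, and let $D:=\bar\partial+B\wedge$. Since $\bar L$ commutes with $\bar Y+\hat A$, we have $D^2=0$. Since $\hat A/c$ is bounded, $B$ is bounded with respect to $\omega$.

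\medskip

\noindent{\it Step 1: solving $Dv=\alpha$.} For $N>0$ let $L^2_N$ be the space of $\C^n$-valued forms that are square integrable for the metric $\omega$ and the measure $e^{N\varphi}\omega^2$. The weight $e^{N\varphi}$ is a Hermitian metric on the trivial bundle with curvature $i\Theta=-N\omega$. In complex dimension two, the curvature term $[i\Theta,\Lambda]$ of the Bochner--Kodaira--Nakano identity \cite[Chapter VII, \S1]{De} therefore acts on $(0,1)$-forms as multiplication by $N$. Thus
\[\|\bar\partial\beta\|^2+\|\bar\partial^*\beta\|^2\geq N\|\beta\|^2\]
for smooth compactly supported $(0,1)$-forms $\beta$. The operator $B\wedge$ and its adjoint are bounded by a constant $C$ independent of $N$, so
\[\|D\beta\|^2+\|D^*\beta\|^2\geq(N/2-2C^2)\|\beta\|^2.\]
Fix $N$ with $N>4C^2$ and $NC_1>2m$. The metric $\omega$ is complete, so by the density lemma of Andreotti and Vesentini this estimate holds for all $\beta$ in the domains of both $D$ and $D^*$. The usual duality argument then shows that every $(0,1)$-form $\alpha\in L^2_N$ with $D\alpha=0$ equals $Dv$ for some $v\in L^2_N$. For these two steps see \cite[Chapter VIII, \S\S1--4]{De}.

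\medskip

\noindent{\it Step 2: an approximate extension.} By Borel's lemma there is a smooth function $\tilde u$ on $SM\times[0,\infty)$, vanishing for $t\geq1$, with $\partial_t^j\tilde u|_{t=0}=(iV)^ju$ for all $j\geq0$. Define a $(0,1)$-form $\alpha$ by
\[\alpha(\bar L)=\bar L\tilde u,\qquad \alpha(\bar Y)=(\bar Y+\hat A)\tilde u-\hat f.\]
Then
\begin{equation}\label{eq:closed}
\bar L\big(\alpha(\bar Y)\big)=(\bar Y+\hat A)\big(\alpha(\bar L)\big),
\end{equation}
which says that $D\alpha=0$. By construction $\alpha(\bar L)$ vanishes to infinite order at $t=0$. The function $\alpha(\bar Y)$ vanishes at $t=0$ by the transport equation. By (\ref{eq:closed}) and induction, so do all its $t$-derivatives. For $t\geq1$ we have $|\alpha|=O(e^{mt})$. Hence $\alpha\in L^2_N$ by Proposition \ref{prop:weight}, and Step 1 gives $v\in L^2_N$ with $Dv=\alpha$.

\medskip

\noindent{\it Step 3: comparing Fourier modes.} We have $\bar L(\tilde u-v)=0$. Taking the $k$-th Fourier mode gives $(\partial_t+k)(\tilde u_k-v_k)=0$, so
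\[v_k=\tilde u_k-e^{-kt}z_k\]
for some $z_k\in L^2(SM)$. As $t\to0$, the right-hand side tends to $u_k-z_k$ in $L^2(SM)$. The weight in $L^2_N$ is not integrable near $t=0$, so $z_k=u_k$. Thus $v_k=-e^{-kt}u_k$ for $t\geq1$, and $v\in L^2_N$ implies
\[\|u_k\|^2_{L^2(SM)}\int_1^\infty e^{-(2k+NC_1)t}\,t^{-N-2}\,dt<\infty.\]
Therefore $u_k=0$ for all $k<-NC_1/2$.
\end{proof}

A conjugacy is a section of a bundle of homomorphisms which solves a transport equation with $f=0$. Hence {\it every conjugacy over an Anosov surface has finite degree}. We record two further consequences of this section.

\begin{Corollary}\label{cor:semistable} Consider two $U(n)$-pairs over an Anosov surface with the same Wilson loops. If their connections define semistable holomorphic bundles $E_0$ and $E$ of the same degree, then the pairs are gauge equivalent.
\end{Corollary}

\begin{proof} By Corollary \ref{cor:livsic} there is a conjugacy $u$, and it has finite degree. Its lowest mode $u_m$ is a non-zero holomorphic map $E_0\to E\otimes\kappa^m$. Since both bundles are semistable and $\deg\kappa>0$, comparing slopes gives $m\geq0$. The same argument applies to $u^{-1}=u^*$, so $u=u_0$.
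\end{proof}

\begin{Corollary} The interior of the transport twistor space of an Anosov surface is holomorphically convex.
\end{Corollary}

\begin{proof} The function $\chi(\varphi_0)$ extends by zero across the zero section. It is then a smooth exhaustion function which is strictly plurisubharmonic outside a compact set. Any complex manifold carrying such a function is holomorphically convex, by the solution of the Levi problem \cite{Gr,Na}.
\end{proof}

\section{The B\"acklund transformations for $G$-pairs}\label{sec:back}

In this section $M$ need not be Anosov. Let $(A,\Phi)$ be a $G$-pair on $P$. We write $\bA=A+\Phi$ and, for a $G^c$-valued function $a$,
\[\bA^a:=a\bA a^{-1}-X(a)a^{-1},\qquad\text{so that}\quad(\bA^a)^b=\bA^{ba}.\]

Suppose that $M$ is covered by open sets $U_j$, and that $a_j$ is an automorphism of $\pi^*P$ over $SU_j$, with each $a_ka_j^{-1}$ independent of the velocity. Gluing the bundles $P|_{U_j}$ by means of the $a_ka_j^{-1}$ produces a bundle $P'$, and the $a_j$ define an isomorphism $a:\pi^*P\to\pi^*P'$. We call $a$ {\it admissible} if the $\bA^{a_j}$ have no Fourier modes below $-1$. As they are $\g$-valued, they then have degree at most one. So they define a pair on $P'$, whose Higgs field is their zeroth mode, and $a$ is a conjugacy from $(A,\Phi)$ to this new pair.

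\subsection{Transformations of the first kind} Let $\xi$ be a smooth section of $\ad P$ with minuscule values, and take $a_j=\exp(\theta_j\xi)$, where $\theta_j$ is an angle coordinate on $SU_j$. These maps satisfy the gluing condition.

\begin{Lemma}\label{lem:first} The isomorphism $a$ is admissible if and only if
\begin{equation}\label{eq:first}
-\star d_A\xi=[d_A\xi,\xi].
\end{equation}
Equivalently, the bundle of parabolic subalgebras $\g_0(-i\xi)\oplus\g_1(-i\xi)$ is holomorphic.
\end{Lemma}

\begin{proof} The minuscule elements form a discrete union of adjoint orbits, so locally we can choose a gauge in which $\xi=i\gamma$ for a constant cocharacter $\gamma$. Then
\[\bA^a=\Ad(e^{\theta\xi})\bA-X(\theta)\xi,\]
and $\Ad(e^{\theta\xi})$ acts on $\g_j(\gamma)$ as $e^{ij\theta}$. Hence $a$ is admissible if and only if $A_{-1}$ takes values in $\g_0(\gamma)\oplus\g_1(\gamma)$. This is the stated holomorphicity.

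On 1-forms $\star=-V$. Both sides of (\ref{eq:first}) are real, so the equation is equivalent to its mode $-1$, namely $-i[A_{-1},\xi]=[[A_{-1},\xi],\xi]$. The two sides multiply the $\g_j(\gamma)$-component of $A_{-1}$ by $-j$ and $-j^2$ respectively. They agree exactly when the component with $j=-1$ vanishes.
\end{proof}

When (\ref{eq:first}) holds we call $a$ a {\it B\"acklund transformation of the first kind}. By the lemma, any conjugacy $u$ for which $u^{-1}V(u)$ is minuscule and independent of the velocity is such a transformation, up to gauge. In particular, the inverse of a transformation of the first kind is again of the first kind. For $G=SO(3)$ we recover the transformation of \cite{P}; it is shown there that $P'$ is trivial when $P$ is.

\subsection{Transformations of the second kind} Fix a simple ideal $\s\subset\g^c$. Let $\ell$ be a holomorphic line subbundle of $\ad P\otimes\C$ whose fibres are spanned by elements of $\cO$. Consider the rank two bundle
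\[W=(\ell\otimes\kappa^{-1})\oplus\C.\]
Its sections are pairs $(\nu,\tau)$, where $\nu\in\Omega_{-1}$ takes values in $\ell$ and $\tau$ is a function on $M$. We give $W$ the holomorphic structure whose holomorphic sections are the solutions of
\begin{equation}\label{eq:second}
\mu_-\nu=0,\qquad \eta_-\tau=\langle\nu,\Phi\rangle.
\end{equation}
Let $\cN\subset W$ be a holomorphic line subbundle, choose local holomorphic generators $(\nu_j,\tau_j)$ of $\cN$, and let $a_j=a(\nu_j,\tau_j)$ as in (\ref{eq:a}). Multiplying $(\nu,\tau)$ by a function $z:U\to\C^*$ multiplies $a(\nu,\tau)$ on the left by $\iota_e(\diag(z/|z|,\bar z/|z|))$. So the $a_j$ satisfy the gluing condition.

\begin{Lemma}\label{lem:second} The resulting isomorphism $a$ is admissible.
\end{Lemma}

\begin{proof} The claim is local. If $\nu\equiv0$, then $a$ is independent of the velocity and there is nothing to prove. Otherwise $\nu$ has isolated zeros, and by continuity it suffices to work at points where $\nu\neq0$. We may also assume that $\tau\neq0$ at the point in question. Indeed, $(\nu,\tau+\varepsilon)$ solves (\ref{eq:second}) as well, and we can let $\varepsilon\to0$.

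Put $n=\nu/\tau\in\Omega_{-1}$. By (\ref{eq:second}),
\begin{equation}\label{eq:riccati}
\mu_-n=-\langle n,\Phi\rangle n.
\end{equation}
Since $n$ takes values in $\cO$, we have $X(n)\in[\g^c,n]$. By (\ref{eq:extremal}), $(\ad n)^3=0$, and hence $(\ad n)^2X(n)=0$. Expanding the exponentials gives
\[\bA^{\exp n}=\bA-n'-\tfrac12[n,n'],\qquad n':=X(n)+[\bA,n]=\mu_-n+[\Phi,n]+\mu_+n.\]
The only possible modes below $-1$ are
\[-\tfrac12[n,\mu_-n]\in\Omega_{-3}\qquad\text{and}\qquad-\mu_-n+\tfrac12[n,[n,\Phi]]\in\Omega_{-2}.\]
Both vanish by (\ref{eq:riccati}) and (\ref{eq:extremal}).

Now write $\nu=ye$, where $e$ is a local unit section of $\ell$ and $y\in\Omega_{-1}$, and let $\rho^2=|\tau|^2+|y|^2$. Then $a=F\exp n$, with
\[F=\iota_e\begin{pmatrix}\tau/\rho&0\\-\bar y/\rho&\rho/\tau\end{pmatrix}.\]
Since $\bar y\in\Omega_1$, neither $F$ nor $F^{-1}$ has negative modes. Hence $\bA^a=(\bA^{\exp n})^F$ has no modes below $-1$.
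\end{proof}

We call $a$ the {\it B\"acklund transformation of the second kind} determined by $(\ell,\cN)$.

\subsection{Relation between the two kinds}

\begin{Lemma}\label{lem:square} Suppose that some minuscule element of $\g$ has a non-zero component in $\s$. Then every transformation of the second kind associated with $\s$ is a composition of two transformations of the first kind.
\end{Lemma}

\begin{proof} Fix a Borel subgroup $B$ containing the maximal torus, and let $\beta$ be the highest root of $\s$, with unit root vector $e$. The given minuscule element is conjugate to $i\gamma$ with $\gamma$ dominant, and then $\beta(\gamma)=1$.

The bundle $\ell$ is a holomorphic reduction of the complexification of $P$ to $Q(\beta^\vee)\supset B$. Applying \S\ref{sub:mero} to the Levi quotient of $Q(\beta^\vee)$, we refine it to a holomorphic reduction to $B$. This in turn gives a smooth reduction of $P$ to the maximal torus. In local sections of the latter, $\ell=\C e$ and $A_{-1}$ takes values in the Lie algebra of $B$, which lies in $\g_0(\gamma)\oplus\g_1(\gamma)$. Hence $\xi=i\gamma$ is a global section of $\ad P$ satisfying (\ref{eq:first}). Let $a'$ be the associated transformation, given locally by $\lambda^\gamma$ with $\lambda=e^{i\theta}$.

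Write $\nu=\lambda^{-1}\nu_0$ with $\nu_0$ independent of the velocity. As $\beta(\gamma)=1$, we have $a(\nu,\tau)=\lambda^{-\gamma}a(\nu_0,\tau)\lambda^\gamma$. Thus the conjugacy $a(a')^{-1}$ is locally $\lambda^{-\gamma}a(\nu_0,\tau)$, and so it is of the first kind.
\end{proof}

\section{The classification result}\label{sec:class}

We shall simplify a conjugacy of finite degree by composing it with transformations of the second kind. The degree need not drop at each step, so we keep track of the type (\ref{eq:cartan}) instead. We begin with a computation in a single fibre.

\begin{Lemma}\label{lem:fibre} Let $u$ be a polynomial loop in $G$ of type $\gamma$, and suppose that $\Ad u|_\s$ has a pole of order at most $N$. Let $\epsilon\in\cO$, and expand
\[\lambda^{N-1}\Ad(u)\epsilon=\nu+\nu'+O(\lambda),\]
where $\lambda\nu$ and $\nu'$ are constant. Assume that $\nu\neq0$. Then $\nu$ takes values in $\cO$, and $[\nu,\nu']=-2\tau\nu$ for some $\tau\in\C$. Moreover, the loop $a(\nu,\tau)u$ has a type $\gamma'$ with
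\[|\gamma'|^2=|\gamma|^2-(N-1)|\beta^\vee|^2,\]
where $\beta$ is a long root of $\s$.
\end{Lemma}

\begin{proof} Write $u=b\lambda^{-\gamma}c$. The hypotheses say that $N$ is the largest eigenvalue of $\ad\gamma$ on $\s$, and that $\Ad(c(0))\epsilon$ has a non-zero component in $\g_N(\gamma)$.

We first normalize $c$. Let $R=Q(-\gamma)$. By the Bruhat decomposition of the flag manifold of lines in $\cO$, the vector $\Ad(c(0))\epsilon$ lies in the $R$-orbit of a unit root vector $e$ for some long root $\beta$ of $\s$. This orbit is contained in $\bigoplus_{j\leq\beta(\gamma)}\g_j(\gamma)$, so $\beta(\gamma)=N$. Consequently $[\g_j(\gamma),e]=0$ for $j>0$, and the orbit map $R\to\cO$, $r\mapsto\Ad(r)e$, is a submersion. We can thus write $\Ad(c)\epsilon=\Ad(r)e$ for an $R$-valued germ $r\in\cG$. By (\ref{eq:parabolic}) we may replace $b$ by $b\lambda^{-\gamma}r\lambda^\gamma$ and $c$ by $r^{-1}c$. After this $\Ad(c)\epsilon=e$, and so
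\[\lambda^{N-1}\Ad(u)\epsilon=\lambda^{-1}\Ad(b)e.\]

The lemma is unaffected if we multiply $u$ on the left by an element of $G$. We may therefore assume that $\Ad(b(0))e=\sigma e$ for some $\sigma\in\C^*$, so that $b(0)\in Q(\beta^\vee)$. Write $b=\exp(\lambda y(\lambda))b(0)$ with $y$ holomorphic, and let $z=\langle e,y(0)\rangle$. Then
\[\nu=\sigma\lambda^{-1}e,\qquad \nu'=\sigma[y(0),e],\]
and (\ref{eq:extremal}) gives $[\nu,\nu']=2\sigma z\,\nu$. Hence $\tau=-\sigma z$.

Next write $b=\exp(z\lambda e^*)\,b'$. Then $b'=\exp(\lambda y'(\lambda))b(0)$, where $y'(0)=y(0)-ze^*$ has no component in $\g_{-2}(\beta^\vee)$. It follows that $\lambda^{\beta^\vee}b'\lambda^{-\beta^\vee}\in\cG$. On the other hand,
\[\begin{pmatrix}-\sigma z&\sigma\lambda^{-1}\\-\bar\sigma\lambda&-\bar\sigma\bar z\end{pmatrix}
\begin{pmatrix}1&0\\z\lambda&1\end{pmatrix}
\begin{pmatrix}\lambda^{-1}&0\\0&\lambda\end{pmatrix}
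=\begin{pmatrix}0&\sigma\\-\bar\sigma(1+|z|^2)&-\bar\sigma\bar z\lambda\end{pmatrix}.\]
Normalizing and applying $\iota_e$, we see that $a\exp(z\lambda e^*)\lambda^{-\beta^\vee}\in\cG$, where $a=a(\nu,\tau)$. Therefore
\[au=\big(a\exp(z\lambda e^*)\lambda^{-\beta^\vee}\big)\big(\lambda^{\beta^\vee}b'\lambda^{-\beta^\vee}\big)\,\lambda^{-(\gamma-\beta^\vee)}\,c\]
has type $\gamma'=\gamma-\beta^\vee$. The formula for $|\gamma'|^2$ follows from $2(\gamma,\beta^\vee)=\beta(\gamma)|\beta^\vee|^2$.
\end{proof}

A conjugacy of finite degree restricts to a polynomial loop on each fibre $S_xM$. Its type $\gamma(x)$ does not depend on the trivializations or on the angle coordinate.

\begin{Proposition}\label{prop:reduce} Let $u$ be a conjugacy of finite degree from $(A_0,\Phi_0)$ to $(A,\Phi)$. Suppose that $U:=\Ad u|_\s$ has degree $N\geq2$ for some simple ideal $\s$. Then there is a transformation $a$ of the second kind of $(A,\Phi)$ such that, outside a finite subset of $M$, the type $\gamma'$ of $au$ satisfies
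\[|\gamma'(x)|^2\leq|\gamma(x)|^2-\delta.\]
Here $\delta>0$ is the smallest squared length of a coroot.
\end{Proposition}

\begin{proof} Since $U$ is real, $U_{-N}\not\equiv0$. The two lowest equations in (\ref{eq:rec}) are
\begin{equation}\label{eq:lowest}
\mu_-U_{-N}=0,\qquad \mu_-U_{-N+1}+(\ad\Phi)U_{-N}-U_{-N}\ad\Phi_0=0.
\end{equation}
The mode $-2N$ of the identity $[Uy,Uy']=U[y,y']$ shows that any two vectors in the image of $U_{-N}$ commute.

Because $\cO$ spans $\s$, \S\ref{sub:mero} provides a holomorphic line subbundle $\ell_0\subset\ad P_0\otimes\C$, spanned by elements of $\cO$, on which $U_{-N}$ is not identically zero. By (\ref{eq:lowest}), $U_{-N}|_{\ell_0}$ is holomorphic. So it vanishes only on a finite set $S$, and its image extends across $S$ to a holomorphic line subbundle $\ell\subset\ad P\otimes\C$.

Let $e_0\in\Omega_{N-1}$ be a local holomorphic generator of $\ell_0\otimes\kappa^{N-1}$, and put
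\[\nu:=U_{-N}e_0\in\Omega_{-1},\qquad \nu':=U_{-N+1}e_0\in\Omega_0.\]
Lemma \ref{lem:fibre} applies at each point outside $S$. It shows that $\ell$ is spanned by elements of $\cO$ and that $\ad\nu'$ preserves $\ell$. By continuity both statements also hold on $S$. Hence there is a smooth local function $\tau$ on $M$ with $[\nu,\nu']=-2\tau\nu$.

By (\ref{eq:lowest}) we have $\mu_-\nu=0$ and $\mu_-\nu'=[\nu,\Phi]+U_{-N}[\Phi_0,e_0]$. The last term commutes with $\nu$, so
\[-2(\eta_-\tau)\nu=[\nu,\mu_-\nu']=[\nu,[\nu,\Phi]]=-2\langle\nu,\Phi\rangle\nu.\]
Thus $(\nu,\tau)$ solves (\ref{eq:second}). A different choice of $e_0$ multiplies $(\nu,\tau)$ by a nowhere vanishing holomorphic function. These local sections therefore span a holomorphic line subbundle of $W$ over $M\setminus S$, which extends across $S$ to a holomorphic line subbundle $\cN$. Let $a$ be the transformation determined by $(\ell,\cN)$. The inequality outside $S$ follows from Lemma \ref{lem:fibre}.
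\end{proof}

\begin{Theorem}\label{thm:main} Let $M$ be a closed oriented surface and $G$ a compact connected Lie group. Up to gauge, every conjugacy of finite degree between $G$-pairs is a composition of finitely many B\"acklund transformations of the second kind, followed by one of the first kind. If $M$ is Anosov, then:
\begin{enumerate}
\item two $G$-pairs are conjugate if and only if one is obtained from the other by finitely many B\"acklund transformations;
\item a $G$-pair is transparent if and only if it is obtained in this way from the trivial pair;
\item transformations of the first kind suffice in {\rm(1)}, or in {\rm(2)}, if and only if for each simple ideal $\s$ some minuscule element has a non-zero component in $\s$.
\end{enumerate}
\end{Theorem}

\begin{proof} Let $u$ have finite degree. Starting from $u^{-1}=u^*$, apply Proposition \ref{prop:reduce} repeatedly, for as long as its hypothesis holds for some simple ideal. The finiteness of the degree is preserved at each step. If the process never stopped, we could choose a point $x$ outside the countable union of the exceptional sets, and $|\gamma(x)|^2$ would become negative.

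Hence there are transformations $a_1,\dots,a_r$ of the second kind such that $b:=a_r\cdots a_1u^{-1}$ has $\Ad b$ of degree at most one. By Lemma \ref{lem:minuscule}, $b^{-1}V(b)$ is minuscule and independent of the velocity. So $b$ and $b^{-1}$ are of the first kind, and $u=b^{-1}a_r\cdots a_1$ is the required factorization.

B\"acklund transformations are conjugacies, so (1) now follows from Theorem \ref{thm:finite}, and (2) from Corollary \ref{cor:livsic}. The condition in (3) is sufficient by Lemma \ref{lem:square}.

Suppose that the condition fails for $\s$. Then transformations of the first kind act trivially on $\s$. Every pair that they produce from the trivial one therefore has curvature with zero $\s$-component. However, for a root $\beta$ of $\s$ the maps $a_j=\exp(i\theta_j\beta^\vee)$ are admissible for the trivial pair. They yield the transparent connection induced by the Levi-Civita connection through the cocharacter $\beta^\vee$. Its curvature is $\pm iK\beta^\vee$ times the area form, and this is not identically zero.
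\end{proof}

\subsection{A normal form for $U(n)$} We now regard $U(n)$-pairs as living on Hermitian vector bundles. A minuscule section has the form $\xi=i(m\,\Id+\Pi)$, where $m\in\Z$ and $\Pi$ is the orthogonal projection onto a subbundle $F\subset E$. Equation (\ref{eq:first}) says that $F$ is holomorphic. So the transformations of the first kind are generated by the twists $e^{im\theta}:\pi^*E\to\pi^*(E\otimes\kappa^{-m})$ and the maps
\[a_F=e^{i\theta}\Pi+\Pi^\perp:\pi^*E\to\pi^*E',\qquad E'=(F\otimes\kappa^{-1})\oplus F^\perp.\]

Given a pair on $E_0$, a {\it chain} is a sequence $(m;F_1,\dots,F_d)$, with $m\in\Z$ and $d\geq0$, subject to the following conditions. Each $F_j$ is a non-zero proper holomorphic subbundle of $E_{j-1}$, and $E_j$ carries the pair obtained from that on $E_{j-1}$ by applying $a_{F_j}$. For $j<d$ we require that $F_{j+1}\cap F_j^\perp=0$ in $E_j$ outside a finite subset of $M$.

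\begin{Theorem}\label{thm:unitary} Let $M$ be Anosov. Two $U(n)$-pairs have the same Wilson loops if and only if they are related by transformations of the first kind. Every conjugacy between them is, up to a gauge equivalence of the target,
\begin{equation}\label{eq:chain}
u=e^{im\theta}a_{F_d}\cdots a_{F_1}
\end{equation}
for a unique chain. Consequently, the gauge classes of transparent $U(n)$-pairs are in 1-1 correspondence with the $U(n)$-orbits of chains starting from the trivial pair.
\end{Theorem}

\begin{proof} By Corollary \ref{cor:livsic} it is enough to prove the statement about (\ref{eq:chain}). By Theorem \ref{thm:finite} we can write $u=u_m+\dots+u_{m+d}$, with $u_m$ and $u_{m+d}$ not identically zero. If $d=0$, then $e^{-im\theta}u$ is a gauge equivalence.

Let $d\geq1$. The mode $u_m$ is holomorphic, so outside a finite set its kernel agrees with a proper holomorphic subbundle $F_1\subset E_0$. Let $\Pi_1$ be the projection onto $F_1$. From $uu^*=\Id$ we get $u_{m+d}u_m^*=0$. Hence $u_{m+d}\Pi_1^\perp=0$, and in particular $F_1\neq0$. Therefore the conjugacy
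\[u':=ua_{F_1}^{-1}=u\,(e^{-i\theta}\Pi_1+\Pi_1^\perp)\]
has its modes between $m$ and $m+d-1$. Its mode $u'_m$ agrees with $u_m$ on $F_1^\perp$, so $\ker u_m'\cap F_1^\perp=0$ outside a finite set. Existence follows by induction on $d$.

Conversely, suppose that $u$ is given by (\ref{eq:chain}) with $d\geq1$. It has no modes below $m$, and $u_m=e^{im\theta}\Pi_d^\perp\cdots\Pi_1^\perp$. Outside a finite set $\Pi_{j+1}^\perp$ is injective on $F_j^\perp$, so the kernel of $u_m$ is $F_1$ there. Thus $u$ determines $m$ and $F_1$. It also determines whether $d=0$, as this is the only case in which the lowest mode is injective. Uniqueness follows by induction, applied to $ua_{F_1}^{-1}$.
\end{proof}

\begin{Remark}\label{rem:complex}{\rm Complex pairs can be reduced to unitary ones by the loop group argument of \cite{PS2}. Let $u$ be a smooth frame of $\pi^*E$ solving $X(u)+(A+\Phi)u=0$ for a complex pair, and fix a Hermitian metric on $E$. The Iwasawa factorization \cite[Theorem 8.1.1]{PrS} gives
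\[u=F_+u_+=F_-u_-,\]
where $u_\pm$ are smooth unitary frames, $F_+$ and its inverse have no negative modes, and $F_-$ and its inverse have no positive modes. The factors are globally defined once we require the zeroth modes of $F_\pm$ to be positive definite. Each of $-X(u_\pm)u_\pm^{-1}$ is skew-Hermitian and has its modes bounded on one side by $\mp1$, so it is a transparent $U(n)$-pair.

Conversely, suppose that $u_\pm$ trivialize two $U(n)$-pairs on $E$, and that $u_+u_-^{-1}=F_+^{-1}F_-$ with $F_\pm$ smooth and with modes as above. Then for $u=F_+u_+=F_-u_-$ the function $-X(u)u^{-1}$ has degree at most one. Hence, on an Anosov surface, the $GL(n,\C)$-pairs conjugate to the trivial pair are exactly those obtained from two chains by a Birkhoff factorization.}
\end{Remark}

\end{document}
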